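\documentclass{article}

\usepackage{indentfirst}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

\begin{document}

\title{Knot Floer homology detects infinitely many knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that infinitely many hyperbolic knots in $S^3$ are determined by their knot Floer homology. The proof uses the relation between knot Floer homology and fixed points of the monodromy. It classifies, up to finitely many exceptions, the fibered knots with Alexander polynomial $t^4-2t^3+t^2-2t+1$ whose next-to-top knot Floer homology has rank $2$.
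\end{abstract}

\section{Introduction}

The knot Floer homology of a knot $K\subset S^3$ is a bigraded vector space $\HFK(K)$, introduced by Ozsv\'ath--Szab\'o \cite{OSzKnot} and Rasmussen \cite{Ras}. We work over $\mathbb Z/2\mathbb Z$, and our knots are unoriented. One says that knot Floer homology {\it detects} $K$ if every knot with the same bigraded group is isotopic to $K$.

Since $\HFK$ determines the genus \cite{OSzGenus} and fiberedness \cite{Gh,NiFibred}, it detects the unknot, the trefoils and the figure-eight knot. Farber--Reinoso--Wang \cite{FRW}, building on Baldwin--Hu--Sivek \cite{BHS}, added $T(2,5)$ to this list. Baldwin--Sivek \cite{BS} added $5_2$ and a twisted Whitehead double of the trefoil. They also proved that HOMFLY homology detects an infinite family of pretzel knots, but all members of that family have the same knot Floer homology. To our knowledge, it has been open whether knot Floer homology detects infinitely many knots. Our main theorem answers this question.

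\begin{thm}\label{thm:Main}
Knot Floer homology detects infinitely many hyperbolic knots in $S^3$.
\end{thm}

We deduce it from a classification. Let $\mathcal K$ be the set of genus two fibered knots $K\subset S^3$ with Alexander polynomial
\[
\Delta(t)=t^4-2t^3+t^2-2t+1
\]
and with $\mathrm{rank}\,\HFK(K,1)=2$. Let $M(K)$ be the Maslov grading of the generator of $\HFK(K,2)$. Both $M(K)$ and membership in $\mathcal K$ can be read from $\HFK(K)$.

\begin{thm}\label{thm:Class}
Every knot in $\mathcal K$ is hyperbolic. There are knots $K_m,J_m\in\mathcal K$, $m\ge0$, with
\[
M(K_m)=m^2+m+1,\qquad M(J_m)=2m^2+1,
\]
such that all but finitely many members of $\mathcal K$ are among these knots and their mirror images.
\end{thm}

The monodromies of $K_m$ and $J_m$ are written down in Section~\ref{sect:Knots}. It follows that, for $m$ sufficiently large, knot Floer homology detects $J_m$ whenever $m^2$ is not a triangular number, and detects $K_m$ whenever $m(m+1)/2$ is not a square. Our proof uses compactness and gives no explicit bound on how large $m$ must be.

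The starting point is the following theorem of Ni. A closely related result is due to Ghiggini--Spano \cite{GS}.

\begin{thm}[{\cite[Theorem~1.2]{NiFP}}]\label{thm:Ni}
Suppose that $K$ is a fibered knot of genus $g$ and that $\HFK(K,g-1)$ has rank $r$. Then some diffeomorphism in the free isotopy class of the monodromy has at most $r-1$ fixed points.
\end{thm}

For $K\in\mathcal K$ this will show that the monodromy has a one-pronged puncture and no other fixed point. Once the puncture is filled in, this last fixed point can be removed. The problem then has two parts: to find the fixed point free maps of the closed surface, and to find the ways of putting the puncture back.

\subsection{Comparisons with earlier work}

Fixed point free monodromies of genus two were studied with train tracks by Farber--Reinoso--Wang \cite{FRW} and Reinoso \cite{Reinoso}. Those papers treat punctures with at least two prongs, where the monodromy commutes with a hyperelliptic involution by an argument of \cite{BHS}. We borrow that argument in Lemma~\ref{lem:OneProng}, but the case we need is the one-pronged case, which they leave aside. There the closed monodromy does not determine the knot. Our tools for it are Brouwer's translation arcs and Nielsen's theory of the circle at infinity. We also use a theorem of Aougab--Futer--Taylor \cite{AFT}.

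Each of our two families is produced by opposite Dehn twists on two curves which become parallel in the closed fiber. This is the fibered form of Osoinach's annulus twist \cite{Osoinach}, described by Abe--Tagami \cite{AT}. For the family obtained in this way from $6_3$, they record Oba's computation that the $d_3$--invariant is quadratic in the twisting parameter. The grading computation in Section~\ref{sect:Knots} is of the same kind. The main work here is to show that there are no other families. This is not automatic, since Hedden--Watson \cite{HW} found infinite families of fibered knots with identical knot Floer homology.

\subsection{Organization}

Section~\ref{sect:Nielsen} recalls some Nielsen theory and turns Theorem~\ref{thm:Ni} into a condition on the circle at infinity. Section~\ref{sect:Closed} treats fixed point free maps of the closed surface. Section~\ref{sect:Knots} constructs $K_m$ and $J_m$, and Section~\ref{sect:Puncture} locates the puncture. Theorems~\ref{thm:Main} and~\ref{thm:Class} are proved in Section~\ref{sect:Main}.

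\section{Nielsen theory at infinity}\label{sect:Nielsen}

Let $\Sigma=\mathbb H/\pi$ be a closed hyperbolic surface of genus two, and let $\mathbb D=\mathbb H\cup S^1$ be the closed disk. A lift to $\mathbb H$ of a homeomorphism of $\Sigma$ extends over $\mathbb D$. By a {\it lift} of a mapping class $\varphi$ we mean the resulting homeomorphism of $S^1$. Lifts act on geodesics through their endpoints.

Fix $e\in\Sigma$ and a point $\tilde e\in\mathbb H$ above it. By taking the lift which fixes $\tilde e$, we identify the mapping classes of $(\Sigma,e)$ lying over $\varphi$ with the lifts of $\varphi$ \cite[Chapter~8]{FM}. Conjugate lifts give conjugate mapping classes, and elements of $\pi$ give point pushing maps.

A {\it source-sink map} is an orientation-preserving homeomorphism $B$ of $S^1$ with exactly two fixed points, a sink $B^+$ and a source $B^-$. We will use two evident properties of such a map.
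\begin{itemize}
\item[(S1)] A closed interval which is mapped into its interior by a positive power of $B$ contains $B^+$.
\item[(S2)] A closed interval which is disjoint from its image is disjoint from all its other iterates.
\end{itemize}
Every nontrivial element of $\pi$ is a source-sink map.

\begin{thm}[Nielsen \cite{Nielsen}; see also \cite{HT,CB}]\label{thm:Nielsen}
Let $G:\mathbb D\to\mathbb D$ be a lift of an orientation-preserving homeomorphism in a pseudo-Anosov class. Then $G$ has a finite even number $2\mu$ of fixed points on $S^1$. They are alternately attracting and repelling in $\mathbb D$, and the fixed point set of $G$ in $\mathbb H$ has index $1-\mu$.
\end{thm}

Call a mapping class {\it fixed point free} if it has a representative without fixed points. By Theorem~\ref{thm:Nielsen}, every lift of a fixed point free pseudo-Anosov class is a source-sink map.

The {\it characteristic polynomial} of $\varphi$ is that of its action on $H_1(\Sigma)$. If this polynomial is irreducible, not cyclotomic, and not a polynomial in $t^k$ for any $k>1$, then $\varphi$ is pseudo-Anosov \cite[Lemma~5.1]{CB}. This applies to
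\begin{equation}\label{eq:Poly}
(t^2-t+1)^2-kt^2
\end{equation}
for every positive nonsquare integer $k$, as one sees from the equation $t+t^{-1}=1\pm\sqrt k$ for its roots. The case $k=2$ is $\Delta$.

\begin{defn}
A lift $F$ of a pseudo-Anosov class of $\Sigma$ is {\it admissible} if the pseudo-Anosov representative of the corresponding class of $(\Sigma,e)$ has one prong at $e$ and no fixed point other than $e$.
\end{defn}

Admissibility is preserved by inversion and by conjugation, including conjugation by a lift of an orientation-reversing homeomorphism.

\begin{lem}\label{lem:OneProng}
Every $K\in\mathcal K$ is hyperbolic, and its monodromy corresponds to an admissible lift.
\end{lem}
\begin{proof}
The monodromy of the closed fiber has characteristic polynomial $\Delta$, so it is pseudo-Anosov. Hence the monodromy on $(\Sigma,e)$ also has a pseudo-Anosov representative $\psi$, and $K$ is hyperbolic. The fixed points of $\psi$ in $\Sigma\setminus\{e\}$ lie in distinct essential Nielsen classes, so there is at most one of them by Theorem~\ref{thm:Ni}. A fixed point with $p$ prongs has index $1$ or $1-p$, and the index is zero exactly when $p=1$. The Lefschetz number of $\psi$ on $\Sigma$ is $2-2=0$. So if $e$ has one prong, there is no other fixed point.

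Suppose that $e$ has at least two prongs. Then $\psi$ is a pseudo-Anosov map of the closed surface with exactly two fixed points, whose indices are opposite. As in \cite{BHS}, $\psi$ commutes with a hyperelliptic involution. The involution preserves indices, so both points are Weierstrass points. A pair of Weierstrass points determines a nonzero class in $H_1(\Sigma;\mathbb Z/2\mathbb Z)$, and $\psi$ fixes this class. This is impossible because $\Delta(1)$ is odd.
\end{proof}

The {\it axis} of a source-sink lift $F$ is the geodesic $A$ oriented from $F^-$ to $F^+$. The two components of $S^1\setminus\{F^\pm\}$ are the {\it sides} of $A$.

\begin{prop}\label{prop:Sinks}
Let $F$ be an admissible lift of $\varphi$. Then $\varphi$ is fixed point free, and for every $g\in\pi\setminus\{1\}$ the sinks of $g$ and $gF$ lie on the same side of the axis of $F$.
\end{prop}
\begin{proof}
Near $e$, the pseudo-Anosov map $\psi$ has the form $\pm(u,v)\mapsto\pm(\lambda u,v/\lambda)$. In the coordinate $z=(u+iv)^2$ it preserves the real axis, and it strictly increases $\mathrm{Re}\,z$ except at $0$. Follow $\psi$ by a small push in the positive real direction which is supported near $e$ and moves $e$. The resulting map $\psi'$ has no fixed point. If $\alpha$ is the real segment from $e$ to $\psi'(e)$, then $\alpha\cup\psi'(\alpha)$ is an embedded arc.

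Extend $F$ over $\mathbb D$ as a lift of $\psi'$. Lift $\alpha$ to a path starting at $\tilde e$, and extend it to $a:\mathbb R\to\mathbb H$ by $a(t+1)=Fa(t)$. The projection of $a$ to $\Sigma$ is injective on every interval of length one, so
\begin{equation}\label{eq:Window}
g\,a(t+u)\ne a(t)\qquad\text{for all }t\text{ and all }u\in[0,1].
\end{equation}
Since $F$ has no fixed point in $\mathbb H$, its orbits have no accumulation point there \cite{Brouwer}. The limit set of a forward orbit is thus a closed invariant subset of $S^1$. It cannot consist of the repelling point alone, so it contains the attracting point, and the orbit converges to $F^+$. The convergence is locally uniform. Arguing likewise for $F^{-1}$, we extend $a$ continuously by $a(\pm\infty)=F^\pm$. Now $g$ fixes neither of $F^\pm$, since otherwise $F$ would normalize a cyclic subgroup of $\pi$. So (\ref{eq:Window}) also holds for $t=\pm\infty$.

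Let $r:\mathbb R^2\to\mathbb D$ be the radial retraction. For $B=g$ or $gF$, the vector field $B(r(x))-x$ vanishes only at $B^\pm$. Its index at the attracting point $B^+$ is $1$. Its total index is $1$, so its index at $B^-$ is $0$. Choose a side $I$, and close up $a$ by an arc running along $I$ outside $\mathbb D$. The winding number of the field along this loop is $\pm1$ if $B^+\in I$, and is $0$ otherwise. The two fields are homotopic through nowhere zero fields along the loop: use (\ref{eq:Window}) on $a$ and linear interpolation on the outer arc. The result follows.
\end{proof}

For disjoint geodesics $\ell,\ell'$, we write $\ell<\ell'$ if $A$ crosses first $\ell$ and then $\ell'$. Points of $A$ are ordered by its orientation, and $q-p$ denotes signed distance.

Suppose that $B$ is a source-sink map and that $BA$ crosses $A$. Then $F^-$ and $F^+$ lie in the same component of $S^1\setminus\{B^\pm\}$, so $B^+$ and $B^-$ lie on the same side of $A$. We say that $A$ {\it follows} $B$ if $B$ moves this component in the direction from $F^-$ to $F^+$. This holds exactly when $B^\pm$ are on the same side as $BF^+$. Note that $A$ follows exactly one of $B,B^{-1}$, and that $BF^+$ and $B^{-1}F^+$ are on opposite sides. Since $gF$ and $g$ agree at $F^\pm$, Proposition~\ref{prop:Sinks} gives:
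\begin{equation}\label{eq:Follow}
\text{if $gA$ crosses $A$, then $A$ does not follow both $g^{-1}$ and $gF$.}
\end{equation}

\begin{lem}\label{lem:Follow}
If $BA$ crosses $A$ and $\ell<B\ell$ for some geodesic $\ell$, then $A$ follows $B$.
\end{lem}
\begin{proof}
Let $U\ni F^-$ and $V\ni F^+$ be the disjoint intervals cut off by $\ell$ and $B\ell$. If $BU=V$, then $U$ contains no fixed point and is moved toward $F^+$. Otherwise $BU$ is complementary to $V$. Then $B^-\in U$ and $B^+\in V$ by (S1), with the same conclusion.
\end{proof}

Fix a diffeomorphism representing $\varphi$. Its lifts to $\mathbb H$ are uniformly bi-Lipschitz. For $p\in A$, let $\hat p$ be the point of $A$ nearest to $F(p)$. The distance from $\hat p$ to $F(p)$ is bounded independently of $F$ and $p$.

\begin{lem}\label{lem:NoCross}
Let $F$ be an admissible lift of $\varphi$.
\begin{itemize}
\item[(1)] If $\ell<g^{-1}\ell<F\ell$ for a geodesic $\ell$ and some $g\in\pi$, then $gA$ does not cross $A$.
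\item[(2)] For every $\varepsilon>0$ there is a constant $C$, independent of $F$, with the following property. If points $p<q$ of $A$ give a self-crossing of the image of $A$ in $\Sigma$ with angle at least $\varepsilon$, then $\hat p-q<C$.
\end{itemize}
\end{lem}
\begin{proof}
(1) We have $\ell<g^{-1}\ell$ and $(gF)^{-1}\ell<\ell$. Apply Lemma~\ref{lem:Follow} and (\ref{eq:Follow}).

(2) Let $gq=p$, so that $gA$ crosses $A$ at $p$. The orthogonal projection of $A$ to the axis of $g$ is monotone, and $g^{-1}p=q$, so $A$ follows $g^{-1}$. Choose a geodesic $\ell$ through $p$ making angles at least $\varepsilon/2$ with $A$ and $gA$. Then $g^{-1}\ell$ crosses $A$ at $q$, and $F\ell$ crosses $A$ at a bounded distance from $\hat p$. Both angles are bounded below in terms of $\varepsilon$. If $\hat p-q$ is large, then $g^{-1}\ell<F\ell$. As in (1), $A$ then follows $gF$, contrary to (\ref{eq:Follow}).
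\end{proof}

\section{Fixed point free maps in genus two}\label{sect:Closed}

Let $\Omega\subset\mathbb H$ be a regular right-angled hexagon. Let $L_0,\dots,L_5$ be the lines containing its sides, in counterclockwise order, and let $r_i$ be the reflection in $L_i$. Map the group generated by the $r_i$ onto $(\mathbb Z/2\mathbb Z)^2$ by sending $r_i$ to $(1,0)$ for even $i$ and to $(0,1)$ for odd $i$. We take $\pi$ to be the kernel, so $\Sigma$ is tiled by four hexagons.

The line $L_i$ covers a simple closed geodesic $E_i$, $i\in\mathbb Z/6\mathbb Z$. Consecutive curves meet once, and the other pairs are disjoint. The curves $E_0,E_2,E_4$ cut $\Sigma$ into two pairs of pants. Let $P$ be the one containing the image of $\Omega$.

Let $\rho$ be the rotation of $\Omega$ with $\rho L_i=L_{i+2}$. The half turn $r_2r_1$ induces the hyperelliptic involution $\iota$. Let $\sigma$ be the isometry of $\Sigma$ induced by $r_2r_1\rho$. It has no fixed point, takes $E_i$ to $E_{i+2}$, exchanges the two pairs of pants, and satisfies $\sigma^3=\iota$. The map $\iota\sigma$ has order three and its quotient is a sphere, so $\sigma^2-\sigma+1=0$ on homology. Writing $T$ for right-handed Dehn twists, define
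\[
\varphi_{n,j}=T_{E_2}^nT_{E_5}^j\,\sigma.
\]
Note that $\varphi_{n,j}(E_0)=E_2$ and $E_0\cdot\varphi_{n,j}^2(E_0)=\pm j$.

\begin{lem}\label{lem:Model}
The class $\varphi_{n,j}$ is fixed point free, and its characteristic polynomial is (\ref{eq:Poly}) with $k=nj$.
\end{lem}
\begin{proof}
Support the twists in thin annuli. Since $\sigma$ moves each annulus off itself, no fixed point is created.

Orient $x=[E_2]$ and $y=[E_5]$ so that $x\cdot\sigma y=1$. We have $x\cdot y=x\cdot\sigma x=y\cdot\sigma y=0$, and $\sigma^{-1}=1-\sigma$ gives $y\cdot\sigma x=1$. Put $D=t^2-t+1$, so that $\sigma(t-\sigma)^{-1}=(t\sigma-1)/D$. On homology, $\varphi_{n,j}$ is a perturbation of $\sigma$ of rank at most two, and
\[
\det(t-\varphi_{n,j})=D^2\det\begin{pmatrix}1&nt/D\\ jt/D&1\end{pmatrix}=D^2-njt^2.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:Closed}
Let $\varphi$ be a fixed point free pseudo-Anosov class of $\Sigma$. Let $c$ be a simple closed curve disjoint from $d=\varphi(c)$, let $f=\varphi^2(c)$, and suppose that $j=|c\cdot f|\ne0$. Then a possibly orientation-reversing homeomorphism takes $c$ to $E_0$ and conjugates $\varphi$ to $\varphi_{n,j}$ for some $n$. Moreover $i(c,f)=j$, and if $j\ge2$ the component of $\Sigma\setminus(c\cup f)$ containing $d$ is an annulus.
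\end{prop}
\begin{proof}
Since $d\cdot f=0$, the classes of $c$ and $d$ are independent. Cutting along $c$ and $d$ gives a four-holed sphere $Q$. Label its boundary components $c^\pm,d^\pm$ so that $\varphi(c^\pm)=d^\pm$. The involution $\iota$ exchanges $c^+$ with $c^-$ and $d^+$ with $d^-$. We represent curves by geodesics and arcs by common perpendiculars, so that all are in minimal position. A {\it $c$--line} is a lift of $c$ to $\mathbb H$, and similarly for other curves.

A simple arc in $Q$ from $c^+$ to $c^-$ is a {\it through arc}. Its isotopy class is preserved by $\iota$. An essential simple arc with both ends on $c^+$, or both ends on $c^-$, is a {\it returning arc}. If $\beta$ is of either kind, then $\varphi\beta$ has its ends on $d$ and is disjoint from $f$. The curve $c$ cuts $f$ and $\varphi\beta$ into {\it pieces}. A piece is {\it inner} if both of its ends are on $c$.

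\step{Step 1. No inner piece of $\varphi\beta$ is isotopic to $\beta$.}

A lift of $\beta$ joins two $c$--lines, which cut off disjoint intervals $H,H'$. If the claim failed, some lift $G$ of $\varphi$ would take this arc to an arc crossing both lines. Then $G$ would map $H$ and $H'$ into the interiors of $H$ and $H'$, in some order. By (S1), both intervals would contain $G^+$.

\step{Step 2. No piece of $f$ is a returning arc. If $\beta$ is a through arc, then no piece of $\varphi\beta$ is a returning arc which can be isotoped off $\beta$.}

Treat first $\Gamma=f$ and then $\Gamma=\varphi\beta$. By symmetry under $\iota$, a counterexample gives disjoint returning pieces $\omega^+$ and $\omega^-=\iota\omega^+$ of $\Gamma$, with $\omega^\pm$ based on $c^\pm$. Being disjoint, they cut off annuli around the two boundary components $d^\pm$. Take them innermost.

Suppose that $\omega^-$ encloses $d^+$. The arc $\varphi\omega^+$ is essential, has both ends on $d^+$, and misses $\Gamma$. So it leaves the annulus around $d^+$ through $c^-$ and finally returns through $c^-$. Its first and last crossings with $c$ have opposite signs, and it has an inner piece with both ends on $c^+$. Such a piece misses $\omega^+\cup\omega^-$, so it is isotopic to $\omega^+$. This contradicts Step~1.

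Suppose that $\omega^+$ encloses $d^+$. Let $\alpha$ be the arc from $c^+$ to $d^+$ in the annulus it cuts off. Then $\varphi\alpha$ runs from $d^+$ to $f$, and its interior misses $\Gamma$. So it either ends on $\omega^+$ or leaves the annulus through $c^+$. Lift $\varphi\alpha$ to an arc from a $d$--line $m$ to an $f$--line $m'$. In both cases there is a $c$--line $\ell$, joined to $m$ by a lift of $\alpha$, which crosses $m'$ or separates it from $m$. Some lift $G$ of $\varphi$ takes this lift of $\alpha$ to the chosen lift of $\varphi\alpha$, so $G\ell=m$ and $Gm=m'$. The interval $H$ cut off by $\ell$ away from $m$ is disjoint from $GH$ but meets $G^2H$. This contradicts (S2).

\step{Step 3. The pieces of $f$.}

By Step~2, $f$ consists of $j$ through arcs. Orient through arcs from $c^+$ to $c^-$. Let $e(\beta)$ be the signed number of crossings of $\varphi\beta$ with $c$, where a crossing is positive if it leaves $Q$ through $c^-$. The Lefschetz number of $\varphi$ is zero, so its characteristic polynomial has the form $t^4-2t^3+at^2-2t+1$. Apply this polynomial to $\varphi^{-1}c$ and intersect with $c$. We get $c\cdot\varphi f=2\,c\cdot f$, that is,
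\begin{equation}\label{eq:Sum}
\sum_{\beta\text{ a piece of }f}e(\beta)=2j.
\end{equation}

Choose a piece $\beta_2$ of $f$ with $e_2=e(\beta_2)\ge2$. Then $\varphi\beta_2$ has inner pieces. They are disjoint from $f$, so by Steps~1 and~2 they are through arcs not isotopic to $\beta_2$. Disjoint through arcs fall into at most two isotopy classes, so these pieces are all isotopic to one arc $\beta_1$. The arc $\varphi\beta_1$ is disjoint from $f$ and $\varphi\beta_2$, so in the same way its inner pieces are all isotopic to $\beta_2$. Put $e_1=e(\beta_1)$. Each $\varphi\beta_i$ crosses $c$ exactly $|e_i|$ times.

The arcs $\beta_1,\beta_2$ cut $Q$ into two squares $D^\pm$ with holes $d^\pm$. Each has its bottom on $c^+$ and its top on $c^-$, and their left sides are $\beta_1$ and $\beta_2$ in some order. The arc $\varphi\beta_1$ must get from $D^+$ to $D^-$, so $e_1\ne0$. Cut $\Sigma$ along $d$ alone and collapse $d^\pm$ to points. In the resulting torus, $\gamma=\varphi\beta_1\cup\varphi\beta_2$ is a simple closed curve, and either push-off of $\gamma$ is isotopic to $f$ in $\Sigma$. In particular $|e_2-e_1|=j$.

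Suppose that $e_1<0$. Then $\gamma$ passes through each $d^\pm$ from the bottom of $D^\pm$ to the top. Pushing it off, we see that $f$ has $e_2$ pieces $\beta_1$ and $|e_1|$ pieces $\beta_2$. The sum in (\ref{eq:Sum}) is then zero, a contradiction.

Suppose that $e_1\ge2$. The first pieces of $\varphi\beta_1$ and $\varphi\beta_2$ run side by side from $d^+$ to the top of $D^+$. After crossing $c$, they continue along $\beta_2$ and $\beta_1$. The segment of $c^+$ between them meets nothing else in $f\cup\gamma$, and it is the bottom of one of the squares. It is the bottom of $D^+$, because the last pieces of the $\varphi\beta_i$ start on the bottom of $D^-$. So there is a loop which leaves $d^+$ between the two first pieces, crosses $c$, and returns to $d^+$ from below. It misses $f$ and crosses $\gamma$ exactly once, which is impossible.

Hence $e_1=1$ and $e_2=j+1$. By (\ref{eq:Sum}), $f$ has $j-1$ pieces $\beta_1$ and one piece $\beta_2$. This proves the last sentence of the proposition.

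\step{Step 4. Uniqueness.}

We now know all the pieces of $f\cup\varphi\beta_1\cup\varphi\beta_2$. There are $2j-1$ copies of $\beta_1$, one copy of $\beta_2$, two first pieces from $d^+$ to the top of $D^+$, and two last pieces from the bottom of $D^-$ to $d^-$. The two first pieces are glued across $c$ to a last piece and an adjacent copy of $\beta_1$. There is only one such adjacent pair on $c^+$. So the gluing is determined up to Dehn twists about $c$.

Let $(\varphi',c')$ be another pair with the same $j$. After conjugating by a homeomorphism, we may assume that the two pairs have the same $c^\pm,d^\pm,\beta_1,\beta_2$. Then, for some $k$, the maps $\varphi'$ and $T_c^k\varphi$ agree on $c^\pm,d,\beta_1,\beta_2$. So $\varphi'=T_c^k\varphi T_c^{k'}T_d^{k''}$. Since $\varphi T_c=T_d\varphi$, conjugating by twists about $c$ and $d$ turns $\varphi'$ into $T_d^{k+k'+k''}\varphi$.

Choose $n_0>0$ such that $n_0j$ is not a square. By Lemma~\ref{lem:Model}, the pair $(\varphi_{n_0,j},E_0)$ satisfies our hypotheses. Hence every pair with this value of $j$ is conjugate to some $(T_{E_2}^k\varphi_{n_0,j},E_0)=(\varphi_{n_0+k,j},E_0)$.
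\end{proof}

Aougab--Futer--Taylor \cite[Theorem~1.1]{AFT} proved the following. If a pseudo-Anosov map $\varphi$ satisfies $i(c,\varphi c)>0$ for every essential simple closed curve $c$, then its Teichm\"uller translation length and $\log\#\mathrm{Fix}(\varphi)$ agree up to additive and multiplicative errors depending only on the surface. Here $\log0$ is read as $0$.

\begin{cor}\label{cor:Closed}
There are finitely many conjugacy classes of fixed point free mapping classes $\varphi$ of $\Sigma$ with characteristic polynomial $\Delta$. If such a class takes an essential curve $c$ off itself, then $(\varphi,c)$ is conjugate, possibly reversing orientation, to $(\varphi_{2,1},E_0)$ or $(\varphi_{1,2},E_0)$.
\end{cor}
\begin{proof}
The class $\varphi$ is pseudo-Anosov. Suppose that $i(c,\varphi c)=0$. Disjoint essential separating curves in $\Sigma$ are isotopic, so $c$ is nonseparating. Since $\Delta$ is irreducible, the classes of $c,\varphi c,\varphi^2c$ are independent. They cannot span an isotropic subspace, so $c\cdot\varphi^2c\ne0$. Proposition~\ref{prop:Closed} applies, and $nj=2$ by Lemma~\ref{lem:Model}.

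If there is no such $c$, we apply \cite{AFT} to the pseudo-Anosov representative, which has no fixed point. Its dilatation is bounded, and bounded dilatation allows only finitely many conjugacy classes \cite[Chapter~14]{FM}.
\end{proof}

\section{Two families of fibered knots}\label{sect:Knots}

Join the midpoints of the sides of $\Omega$ on $L_0$ and $L_1$, and continue inside $r_1\Omega$ to the midpoint of its side on $L_2$. The images of this path under the powers of $r_2r_1\rho$ cover a simple closed curve $s$, which cuts off three alternate corners of each hexagon. Parametrize $s$ by $\mathbb R/12\mathbb Z$ so that it meets $E_i$ at the positions $i$ and $i+6$, and so that $\sigma$ adds $2$ to the position. The curve $s$ divides $\Sigma$ into one-holed tori $X$ and $X'$. The point $E_i\cap E_{i+1}$ lies in $X$ for odd $i$ and in $X'$ for even $i$. It forms a triangle with the segment $[i,i+1]$ of $s$.

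Place $e$ at position $2$, with $\tilde e\in L_2$ the end of the path above. Let $S$ be $\Sigma$ minus a small open disk around $e$. Define $h$ by applying $\sigma$ and then sliding $\sigma(e)$ back to $e$ along $s$. On $X$ and $X'$ this gives the monodromies of the two trefoils, so we regard $h:S\to S$ as the monodromy of the square knot. Let $z_1$ and $z_2$ be the push-offs of $E_2$ which cross $s$ just ahead of $e$ and just behind $e$, respectively. Let $z_3=E_5$. Define
\[
\Phi(a_1,a_2,j)=T_{z_1}^{a_1}T_{z_2}^{a_2}T_{z_3}^{j}\,h,\qquad n=a_1+a_2.
\]
On the closed surface this map becomes $\varphi_{n,j}$.

\begin{lem}\label{lem:Sphere}
If $nj=2$, then $(S,\Phi(a_1,a_2,j))$ is an open book decomposition of $S^3$.
\end{lem}
\begin{proof}
Base $\pi_1(S)$ at the point of $s\cap\partial S$ just ahead of $e$. The arcs of $z_1$ and $z_3$ cut each of $X,X'$ into a disk. Let $u,v\in\pi_1(X)$ and $u',v'\in\pi_1(X')$ be the dual generators. Orient them so that the two push-offs of $s$ read $uvu^{-1}v^{-1}$ and $u'v'u'^{-1}v'^{-1}$.

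For $i\in\mathbb Z$, let $x_i$ be the loop in $X$ which follows $s$ from position $2$ to position $i$, follows $E_i$ to position $i+6$, and follows $s$ from $i+6$ back to $2$. Define $x_i'$ in $X'$ in the same way. Then $h(x_i)=x_{i+2}$ and $h(x_i')=x'_{i+2}$. Reading off crossings with $z_1$ and $z_3$, we get
\begin{gather*}
x_{-2}=vu^{-1},\qquad x_0=u^{-1},\qquad x_2=uv^{-1}u^{-1},\\
x'_{-4}=v',\qquad x'_{-2}=u'^{-1},\qquad x'_0=(u'v')^{-1},\qquad x_2'=u'v'^{-1}u'^{-1}.
\end{gather*}
The curve $z_1$ is represented by $w=x_2x_2'^{-1}=uv^{-1}u^{-1}u'v'u'^{-1}$, and $\partial S$ by $\partial=vwv'^{-1}$. The curve $z_2$ is represented by $w\partial^{-1}$ when it is reached through $X$, and by $\partial^{-1}w$ when it is reached through $X'$. The loop $w$ misses the three curves $z_i$. Each of $u,u'$ crosses $z_1$ and then $z_2$ in the same direction, and misses $z_3$.

In the fundamental group of the ambient manifold, every loop has the same image under $T_{z_1}^{a_1}T_{z_2}^{a_2}T_{z_3}^j$ as under $h^{-1}$. For $w,u,u'$ this says
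\begin{align}
w&=u^{-1}u'v',\label{eq:R1}\\
w^{a_1}u\,(w\partial^{-1})^{a_2}&=uv^{-1},\label{eq:R2}\\
w^{a_1}u'(\partial^{-1}w)^{a_2}&=v'^{-1},\label{eq:R3}
\end{align}
up to changing the signs of both $a_1$ and $a_2$, which does not affect the argument.

Substituting $u'v'=uw$ into the definition of $w$ gives $uv^{-1}=wu'w^{-1}$. Hence
\[
\partial^{-1}=v'w^{-1}v^{-1}=u'^{-1}uv^{-1}=u'^{-1}wu'w^{-1}.
\]
Now (\ref{eq:R3}) becomes $w^nu'=v'^{-1}$, so $u=w^{-n-1}$ by (\ref{eq:R1}). Then (\ref{eq:R2}) becomes $w^{-a_2}u'^{-1}w^{a_2}=w$, so $u'=w^{-1}$. Thus all four generators are powers of $w$. The first homology has order $|\Delta(1)|=1$, so the manifold is simply connected. It is $S^3$ by Perelman's theorem.
\end{proof}

We need a few facts about the curves $z_i$. For real $t\not\equiv i\pmod6$, let $E_i(t)\subset S$ be the curve obtained from $E_i$ by putting the puncture at position $t$ and sliding it along $s$ to position $2$. Then $hE_i(t)=E_{i+2}(t+2)$, and
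\begin{gather*}
z_1=E_2(t)\ \text{ for }t\in(-4,2),\qquad z_2=E_2(t)\ \text{ for }t\in(2,8),\\
z_3=E_5(t)\ \text{ for }t\in(-1,5).
\end{gather*}
Each of these intervals overlaps its translate by $2$, so $hz_i$ is disjoint from $z_i$. Each interval abuts its translate by $6$, so $z_i$, $h^3z_i$ and $\partial S$ bound a pair of pants. In particular $h^3z_1=z_2$ as unoriented curves.

\begin{lem}\label{lem:Grading}
Let $(n,j)=(2,1)$ or $(1,2)$. The binding $K$ of $\Phi(a_1,a_2,j)$ belongs to $\mathcal K$, and
\[
M(K)=\frac{jx^2+j+2}4,\qquad x=a_1-a_2+\epsilon,
\]
where $\epsilon=\pm1$ is a fixed sign.
\end{lem}
\begin{proof}
For any values of the exponents, $\Phi^{-1}z_i=h^{-1}z_i$ is disjoint from $z_i$ and homologically independent of it. After surgery on $z_i$ with the page framing, another page can therefore be compressed once on each side, and it becomes a disk. So the knot Floer homology of the binding in the surgered manifold vanishes in Alexander grading $1$. By the surgery exact triangle \cite[Section~8]{OSzKnot}, the bindings of $\Phi$ and $T_{z_i}\Phi$ have the same rank in this grading. The rank is $2$ for the square knot, so it is $2$ for $K$. By Lemmas~\ref{lem:Model} and~\ref{lem:Sphere}, $K\in\mathcal K$.

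For a fibered knot in $S^3$, the top generator has Maslov grading $d_3+\frac12$, where $d_3$ is the homotopy invariant of the supported contact structure, normalized to be $-\frac12$ for the tight one \cite{OSzContact}. The grading is $2$ for the square knot. Our contact structure comes from that of the square knot by contact $(\mp1)$--surgeries on Legendrian copies of the $z_i$, one for each twist $T_{z_i}^{\pm1}$. By \cite{DGS}, these surgeries change $d_3$ by
\begin{equation}\label{eq:d3}
\tfrac14\big(\mathbf r^{T}\Lambda^{-1}\mathbf r-3\,\mathrm{sign}\,\Lambda-2N\big)+q.
\end{equation}
Here $\Lambda$ is the linking matrix, $\mathbf r$ is the vector of rotation numbers, $q$ is the number of left-handed twists, and $N=n+j+2q$ is the number of surgeries.

On homology $(1-h)^{-1}=h$, so the Seifert form of the square knot is $\pm z\cdot hz'$. Orient $z_1$ and $z_2$ in parallel. All page framings are $0$. With a suitable orientation of $z_3$, a copy of $z_3$ has linking number $1$ with each copy of $z_1$ or $z_2$, and all other linking numbers are $0$.

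Rotation numbers are winding numbers with respect to an $h$--invariant framing of $S$. When $z_i$ and $h^3z_i$ are oriented in parallel, their winding numbers differ by $\pm2$, as they cobound a surface of Euler characteristic $-2$. These numbers are also opposite, as $h^3=-1$ on homology. So $\mathrm{rot}(z_1)=-\mathrm{rot}(z_2)=\pm1$ and $\mathrm{rot}(z_3)=\pm1$. Reversing all orientations if necessary, assume that $\mathrm{rot}(z_1)=1$, and put $\epsilon=\mathrm{rot}(z_3)$.

Solve $\Lambda\mathbf y=\mathbf r$. Let $Y$ be the sum of the entries of $\mathbf y$ belonging to copies of $z_3$. The entry for a twist $T_{z_i}^{\pm1}$, $i=1,2$, is then $\pm(Y-\mathrm{rot}(z_i))$. The remaining equations give $Y=j(nY-x)$, so $Y=jx$. Hence $\mathbf r^T\mathbf y=jx^2-n$. The block of $\Lambda$ belonging to $z_1,z_2$ is diagonal, with signature $-n$. Splitting it off leaves a $j\times j$ matrix with eigenvalues $-1,\dots,-1,nj-1$. So $\mathrm{sign}\,\Lambda=2-n-j$, and (\ref{eq:d3}) equals $(jx^2+j-6)/4$.
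\end{proof}

We next describe the lifts corresponding to these monodromies. For a line $L$ of the hexagonal tiling, let $H(L)\subset S^1$ be the closed interval cut off by $L$ on the side away from $\Omega$. Let $R$ be the reflection of $\Omega$ which exchanges $L_0$ with $L_2$ and $L_3$ with $L_5$. It descends to $\Sigma$, where
\[
R\varphi_{n,j}R=T_{E_0}^{-n}T_{E_3}^{-j}\sigma^{-1}=\varphi_{n,j}^{-1}.
\]

\begin{lem}\label{lem:Lifts}
The classes $\Phi(a_1,a_2,j)$ with $a_1+a_2=n$ correspond exactly to the lifts of $\varphi_{n,j}$ which take $H(L_0)$ to the closure of $S^1\setminus H(L_2)$. In the situation of Lemma~\ref{lem:Grading}, the knot $K$ depends only on $j$ and $|x|$.
\end{lem}
\begin{proof}
The lift corresponding to $h$ is $r_2r_1\rho$, which has the stated property. The lifts of the $T_{z_i}$ fixing $\tilde e$ preserve $H(L_2)$. The lifts of $\varphi_{n,j}$ with the stated property form a coset $\{k^pF_0\}$, where $k=r_3r_1$ generates the stabilizer of $L_2$ in $\pi$. The point push $T_{z_1}T_{z_2}^{-1}$ corresponds to $k^{\pm1}$. This proves the first claim.

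The map $F\mapsto RF^{-1}R$ preserves this coset. Every member of the coset conjugates $RkR=r_5r_1$ to $k$, so the map has the form $p\mapsto p_0-p$. Thus it acts on $x$ by a reflection. The mapping tori of $(\Sigma,e)$ given by $F$ and $RF^{-1}R$ are orientation-preservingly homeomorphic, so the two knots are equal \cite{GL}. The reflection therefore preserves $M$, and so it is $x\mapsto-x$.
\end{proof}

\begin{defn}\label{defn:Knots}
For $m\ge0$, let $K_m$ be the knot with $(n,j)=(2,1)$ and $|x|=2m+1$. Let $J_m$ be the knot with $(n,j)=(1,2)$ and $|x|=2m$.
\end{defn}

By Lemma~\ref{lem:Grading}, these knots have the gradings stated in Theorem~\ref{thm:Class}.

\section{The position of the puncture}\label{sect:Puncture}

In this section, $\varphi$ has characteristic polynomial $\Delta$, and $F_1,F_2,\dots$ are admissible lifts of $\varphi$, no two of which are conjugate under $\pi$. Let $A_i$ be their axes. We will pass to subsequences freely.

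\begin{prop}\label{prop:Puncture}
For infinitely many $i$, the mapping class of $(\Sigma,e)$ given by $F_i$ is conjugate, possibly reversing orientation, to some $\Phi(a_1,a_2,j)$ with $(n,j)=(2,1)$ or $(1,2)$.
\end{prop}

For a geodesic $\ell$, let $\tau_i(\ell)$ be the length of the orthogonal projection of $A_i$ to $\ell$.

\begin{lem}\label{lem:Spiral}
The numbers $D_i=\inf_{p\in A_i}(\hat p-p)$ tend to $+\infty$. Along a subsequence, there are a simple closed geodesic $c$ disjoint from $\varphi c$ and $c$--lines $\ell_i$ with $\tau_i(\ell_i)\to\infty$.
\end{lem}
\begin{proof}
Up to conjugation by $\pi$, only finitely many lifts move some point by less than a given distance. So $\inf|\hat p-p|\to\infty$. The sign is positive, because $F_i$ moves the perpendicular to $A_i$ at $p$ toward $F_i^+$.

Call a geodesic segment {\it stable} or {\it unstable} if it has a fixed large length and stays very close to a leaf of the stable or unstable lamination of $\varphi$. These laminations are minimal and transverse. So we can choose the constants such that in $\Sigma$ every stable segment crosses every unstable segment at a definite angle.

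Each $A_i$ contains segments of both kinds. Indeed, in the flat metric of $\varphi$, the geodesic with the same endpoints is invariant under the affine lift $F_i$. It is not everywhere parallel to the contracting foliation, since $F_i$ has no fixed point on it. The forward iterates of a suitable straight piece therefore follow unstable leaves for arbitrarily long distances, and so does $A_i$. The same reasoning applies to $F_i^{-1}$.

By Lemma~\ref{lem:NoCross}(2), the distance along $A_i$ from a stable segment to an unstable one is at least $D_i$ minus a constant. So for large $i$ there is an arc in $A_i$ of length $D_i/2$ containing neither. By compactness of the unit tangent bundle, we can find points $p_i<q_i$ in its middle third such that $q_i-p_i\to\infty$ and the tangent vectors at $p_i$ and $q_i$ have the same limit in $\Sigma$. Let $\lambda$ be the geodesic tangent to this limit.

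Near $p_i$ and near $q_i$ the image of $A_i$ converges to $\lambda$, and near $\hat p_i$ it converges to $\varphi\lambda$. Both $\hat p_i-q_i$ and $\hat q_i-\hat p_i$ tend to $+\infty$. So Lemma~\ref{lem:NoCross}(2) shows that $\lambda$ crosses neither itself nor $\varphi\lambda$. The closure of $\lambda$ thus contains a minimal lamination $\nu$ which does not cross $\varphi\nu$. By our choice of arc, $\nu$ is neither the stable nor the unstable lamination. So $\nu\ne\varphi\nu$, and the two are disjoint. If $\nu$ were not a closed geodesic, $\nu$ and $\varphi\nu$ would fill two disjoint one-holed tori, and $\varphi$ would preserve their common boundary. Hence $\nu$ is the required curve $c$.
\end{proof}

By Corollary~\ref{cor:Closed}, we may now assume that $\varphi=\varphi_{n,j}$ with $(n,j)=(2,1)$ or $(1,2)$, and that $c=E_0$. Put $b=\varphi^{-1}c$, $d=\varphi c=E_2$ and $f=\varphi^2c$, and let $Q$ be $\Sigma$ cut along $c\cup d$. We drop the index $i$ and take it to be large. The $c$--lines and $d$--lines crossed by $A$ are totally ordered by $<$, and $\ell<F\ell$ for every $c$--line $\ell$ among them.

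\begin{lem}\label{lem:Consecutive}
There is a $c$--line $\ell_1$ crossed by $A$ such that no $c$--line or $d$--line lies between $\ell_1$ and $F\ell_1$.
\end{lem}
\begin{proof}
Call a line, depending on $i$, {\it long} if $\tau\to\infty$ for it. The image of a long line under $F$ is long. We make three observations.

\step{(a) $A$ crosses every long $c$--line $\ell$.}
Let $g^{-1}$ generate the stabilizer of $\ell$ and translate in the direction of $A$. Let $m$ be the perpendicular to $\ell$ at the midpoint of the projection of $A$. Since $D_i\to\infty$, we have $m<g^{-1}m<Fm$. So $gA$ does not cross $A$, by Lemma~\ref{lem:NoCross}(1). But it would cross $A$ if both ends of $A$ were on one side of $\ell$.

\step{(b) If $\ell<\ell'<F\ell$ for $c$--lines $\ell,\ell'$, then $|\tau(\ell)-\tau(\ell')|$ is at most the length of $c$.}
By Lemma~\ref{lem:NoCross}(1), $A$ crosses none of the geodesics $gA$ with $g\ell'=\ell$. These geodesics cross $\ell$ and form one orbit under its stabilizer. Comparing the projections of their endpoints to $\ell$ with those of $A$ gives the bound.

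\step{(c) There are no $c$--lines with $\ell<\ell'<F\ell<\ell''<F\ell'$ and $\ell'$ long.}
By (b), $\ell$ and $\ell''$ would be long too. We would have
\[
\ell''<F\ell'<F^2\ell<F\ell''.
\]
Distinct lifts of $c,d,f$ stay close only for a bounded distance. So $A$ has long stretches along $\ell''$, $F^2\ell$ and $F\ell''$, in this order and with bounded overlaps. Since $c$ crosses $f$, there are points $p,q$ near the middles of the first two stretches which give a self-crossing in $\Sigma$ at a definite angle. The point $\hat p$ is deep inside the third stretch, so $\hat p-q\to\infty$. This contradicts Lemma~\ref{lem:NoCross}(2).

\medskip
Let $\ell$ be the long $c$--line given by Lemma~\ref{lem:Spiral}. Let $\ell_1$ be the first $c$--line with $\ell_1\le\ell<F\ell_1$. It is long by (b). If a $d$--line $F\ell_0$ lay between $\ell_1$ and $F\ell_1$, the choice of $\ell_1$ would give $\ell_0<\ell_1<F\ell_0<\ell<F\ell_1$, contrary to (c).

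Suppose that some $c$--line lies between $\ell_1$ and $F\ell_1$, and let $\ell_2$ be the first. By (c), no $c$--line lies between $F\ell_1$ and $F\ell_2$. Hence $\ell_1$ and $\ell_2$ are not separated by any $b$--line, $c$--line or $d$--line. If $j=2$, this is impossible: by Proposition~\ref{prop:Closed}, the component of $\Sigma\setminus(b\cup d)$ containing $c$ is an annulus.

If $j=1$, this component is a one-holed torus $W$, which we take to have geodesic boundary. Cutting $W$ along $c$ gives a pair of pants, and $\ell_1,\ell_2$ lie on the boundary of one lift of it. Let $\beta$ be the seam from $c^+$ to $c^-$. The lifted pair of pants retracts onto a tree made of $c$--lines and lifts of $\beta$. Let $\tilde\beta$ be the first lift of $\beta$ on the path from $\ell_1$ to $\ell_2$ in this tree. Let $H\ni F^-$ and $H'$ be the disjoint intervals cut off by the $c$--lines at its two ends.

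The arc $\varphi\beta$ lies in $Q$. It crosses $\beta$, for otherwise $W$ and $\varphi W$ would be disjoint and $\varphi$ would be reducible. Choose a lift $G$ of $\varphi$ such that $G\tilde\beta$ crosses $\tilde\beta$. The four intervals
\[
H,\quad GH,\quad H',\quad GH'
\]
are disjoint and occur in this cyclic order. Since $G$ moves $H$ and $H'$ in the same direction, its two fixed points lie together in the gap between $GH$ and $H'$, or together in the gap between $GH'$ and $H$. Conjugating $G$ by the lift of $\iota$ which reverses $\tilde\beta$ exchanges these cases and gives another lift of $\varphi$. So we may assume the second case.

The arc $G\tilde\beta$ meets the lifted pair of pants in a single segment. This segment covers the simple arc separating $c^+$ from $c^-$, so it meets the tree only once. Hence $\ell_2$ is on the same side of it as $H'$. It follows that $F^+$ lies between $GH$ and $GH'$, in the arc containing $H'$. Thus $A$ separates $GH$ from $G^+$. On the other hand, $g=GF^{-1}$ maps $FH$ onto $GH$, which lies in the interior of $FH$. So $g\ne1$ and $g^+\in GH$. This contradicts Proposition~\ref{prop:Sinks}.
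\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Puncture}]
Conjugating by an element of $\pi$ or a lift of $\iota$, we may assume that $\ell_1=L_0$ and $F^-\in H(L_0)$. By Lemma~\ref{lem:Consecutive}, $L_0$ and $FL_0$ bound the lift $\widetilde Q$ of $Q$ containing $\Omega$. Their common perpendicular $\tilde\delta$ covers an arc $\delta$ in $Q$ from $c$ to $d$. It starts in the pair of pants $P$. It also ends in $P$, because $\sigma$ exchanges the two pairs of pants. We will show that $\delta$ is a seam of $P$.

First, $\delta$ is simple. Let $V\ni F^+$ be the interval cut off by $FL_0$. If $g\ne1$ stabilizes $\widetilde Q$, then $gF$ maps the closure of $S^1\setminus H(L_0)$ onto its subinterval $gV$. So $(gF)^+\in gV$. Suppose that $g\tilde\delta$ crosses $\tilde\delta$. Then $gA$ crosses $A$, so $g^+$ and $g^-$ are on the same side of $A$, while $gV$ and $g^{-1}V$ are on opposite sides. This contradicts Proposition~\ref{prop:Sinks} for one of $g,g^{-1}$.

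Suppose now that $\delta$ crosses $E_4$. Its initial segment is a simple arc in $P$ from $E_0$ to $E_4$. Conjugating by the stabilizer of $L_0$, we may assume that $\tilde\delta$ crosses $L_4$, so $F^+\in H(L_4)$. The lines $m=r_4L_2$ and $m'=r_4L_0$ are boundary lines of $\widetilde Q$ different from $FL_0$. The intervals $H(m)$ and $H(m')$ lie in $H(L_4)$, in this counterclockwise order, and neither contains $F^+$.

Simple arcs joining two given boundary components of $Q$ are classified by their slopes. Normalize slopes so that $E_4$ has slope $\infty$ and the disjoint arcs $E_3\cap Q$, $E_5\cap Q$ have slope $0$. The lifts which start on $L_0$ and cross $L_4$ are ordered by slope, and $L_5$ joins $L_0$ to $m'$. So the sign of the slope of $\delta$ decides on which side of $H(m')$ the point $F^+$ lies. Replacing $F$ by the admissible lift $RF^{-1}R$ replaces $\delta$ by $R\delta$, which has the opposite slope. We may therefore assume that $F^+$ lies in the component of $H(L_4)\setminus H(m')$ containing $H(m)$.

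For $k=1,3$, the isometry $r_4r_k\rho$ is a lift of $\sigma$ taking $H(L_0)$ to $H(m)$. Let $\mathcal T_k$ be the lift of $T_{E_2}^nT_{E_5}^j$ which fixes the center of the hexagon $r_4r_k\Omega$, and put
\[
G_k=\mathcal T_k\,r_4r_k\rho.
\]
The lines $m$ and $Y_k=r_4r_k\rho L_3$ contain sides of this hexagon, and they cover $E_2$ and $E_5$. So $\mathcal T_k$ fixes their endpoints, and $G_kH(L_0)=H(m)$. The element $G_kF^{-1}\in\pi$ maps $FH(L_0)$ onto its subinterval $H(m)$, so its sink is in $H(m)$. By Proposition~\ref{prop:Sinks}, $G_k^+$ is on the same side of $A$ as $H(m)$. But for $\xi\in H(m)$, the map $G_k$ has no fixed point on the arc which runs from $H(L_0)$ through $H(m)$ to $G_k\xi$. We conclude:
\begin{equation}\label{eq:Excluded}
\text{$F^+$ is not on the arc from $H(L_0)$ through $H(m)$ to $G_k\xi$.}
\end{equation}

Let $\xi$ be the endpoint of $L_3$ in $H(m)$. Then $r_4r_1\rho\xi$ is the endpoint of $Y_1$ in $H(m')$, so $G_1\xi\in H(m')$. By (\ref{eq:Excluded}), $F^+$ is not between $H(m)$ and $H(m')$.

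Next let $\xi$ and $\zeta$ be the clockwise ends of $H(m)$ and $H(L_4)$. Translation along $L_3$ by one period takes $m$ to $L_2$ and moves $\xi$ clockwise inside $H(L_3)$. The isometry $r_4r_3\rho$ takes $L_2$ to $L_4$, and takes $H(L_3)$ to $H(Y_3)\subset H(L_3)$. So translation along $Y_3$ by one period moves $r_4r_3\rho\xi$ clockwise to $\zeta$. All our twists are right-handed. Hence $\mathcal T_3$ acts on $H(Y_3)$ by a map which moves no point counterclockwise, followed by the clockwise translation through $j\ge1$ periods. So $G_3\xi$ is at $\zeta$ or clockwise beyond it, and it stays in $H(Y_3)$, which is disjoint from $H(L_0)$. By (\ref{eq:Excluded}), $F^+$ is not between $H(m)$ and $\zeta$.

No position is left for $F^+$, so $\delta$ does not cross $E_4$. It is therefore the seam of $P$ from $E_0$ to $E_2$. After conjugating by the stabilizer of $L_0$, we have $FL_0=L_2$. Since $FH(L_0)$ contains $F^-$, it is the closure of $S^1\setminus H(L_2)$. Lemma~\ref{lem:Lifts} completes the proof.
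\end{proof}

\section{Proof of the main theorem}\label{sect:Main}

\begin{proof}[Proof of Theorem~\ref{thm:Class}]
Hyperbolicity was proved in Lemma~\ref{lem:OneProng}. The knots of Definition~\ref{defn:Knots} belong to $\mathcal K$ and have the stated gradings.

Suppose that infinitely many knots in $\mathcal K$ are different from all $K_m$, $J_m$ and their mirror images. Their monodromies correspond to admissible lifts. By Proposition~\ref{prop:Sinks}, the closed monodromies are fixed point free. By Corollary~\ref{cor:Closed}, we may pass to an infinite subset and assume that they all equal one class $\varphi$. Knots are determined by their oriented complements \cite{GL}, so no two of the lifts are conjugate under $\pi$. By Proposition~\ref{prop:Puncture}, one of the knots has the same complement as some $K_m$ or $J_m$, up to orientation. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
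By the symmetries of knot Floer homology, the mirror image of $K\in\mathcal K$ has grading $4-M(K)$. So the mirror images of the $K_m$ and $J_m$ all have $M\le3$. Choose $M_0\ge3$ which also bounds $M$ on the finitely many exceptions in Theorem~\ref{thm:Class}.

Suppose that $2m^2+1>M_0$ and $\HFK(K)\cong\HFK(J_m)$. Then $K\in\mathcal K$ and $M(K)=2m^2+1$. By Theorem~\ref{thm:Class}, either $K=J_m$, or $K=K_k$ with $k(k+1)/2=m^2$. So $J_m$ is detected whenever $m^2$ is not triangular. In the same way, $K_m$ is detected whenever $m^2+m+1>M_0$ and $m(m+1)/2$ is not a square.

If $m$ is prime, then $2m^2$ is not a product of two consecutive integers. Hence knot Floer homology detects $J_m$ for every sufficiently large prime $m$. These hyperbolic knots are distinct, since their gradings $M$ differ.
\end{proof}

\end{document}
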